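\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mylemma}[mythm]{Lemma}
\newtheorem{mycor}[mythm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myrmk}[mythm]{Remark}

\newcommand{\ot}[1]{\widetilde{#1}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{A virtually CAT(0) group that is not semihyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $2$-dimensional CAT(0) group with an automorphism of order two whose fixed subgroup is distorted.
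It follows that a finite extension of a CAT(0) group need not be CAT(0), or even semihyperbolic, and that semihyperbolicity is not a quasi-isometry invariant.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated group, with word metric $d$ and word length $|\cdot|_\Gamma$.
A \textbf{bicombing} of $\Gamma$ assigns to every pair $g,h\in\Gamma$ an eventually constant path $c_{g,h}:\bN\to\Gamma$ from $g$ to $h$.
Following Alonso and Bridson \cite{AB95}, we call $\Gamma$ \textbf{semihyperbolic} if it has a bicombing with the following properties:
\begin{enumerate}[label=(\roman*)]
\item\label{it:qg} Until they become constant, the paths are quasi-geodesics with uniform constants;
\item\label{it:ft} There is a constant $C$ such that $d(c_{g,h}(t),c_{g',h'}(t))\le C\,(d(g,g')+d(h,h')+1)$ for all $g,h,g',h'$ and $t$;
\item\label{it:eq} $k\cdot c_{g,h}=c_{kg,kh}$ for all $k,g,h\in\Gamma$.
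\end{enumerate}
A group is \textbf{CAT(0)} if it acts properly and cocompactly by isometries on a CAT(0) space.
CAT(0) groups are semihyperbolic \cite{AB95}.

The existence of a bicombing satisfying \ref{it:qg} and \ref{it:ft} is invariant under quasi-isometry.
The issue is whether \ref{it:eq} can be recovered, and for central extensions this issue gave rise to the notion of weakly bounded class.
Gersten \cite{Ger92} lifted bicombings to central extensions with bounded Euler class.
Neumann and Reeves \cite[\S4]{NR96} noticed that a weakly bounded class suffices, and were thus led to ask whether the two conditions are equivalent.
They are not: Frigerio and Sisto \cite{FS} found a finitely generated counterexample, and Ascari and Milizia \cite{AM} found a CAT(0) one, thereby disproving a conjecture of Gromov.

These examples separate a quasi-isometry invariant condition from its algebraic counterpart, but they do not obstruct \ref{it:eq}, precisely because weak boundedness is enough for that purpose.
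They leave untouched the underlying question, which goes back to \cite{AB95}: is semihyperbolicity a quasi-isometry invariant?
To our knowledge, it was not even known whether a finite extension of a CAT(0) group has to be semihyperbolic, or has to be CAT(0).

Our main result answers these questions in the negative.

\begin{mythm}\label{mainthm}
There are a group $G$ and an automorphism $\sigma$ of $G$ of order two with the following properties:
\begin{enumerate}
\item\label{it:cat} $G$ is the fundamental group of a finite, locally CAT(0), piecewise Euclidean $2$-complex;
\item\label{it:dist} The fixed subgroup $K=\{g\in G:\sigma(g)=g\}$ is a finitely generated free group, and it is distorted in $G$: there are $\alpha>1$, $c>0$ and infinitely many $k\in K$ with $|k|_K\ge c\,|k|_G^\alpha$;
\item\label{it:notsh} The groups $G\rtimes_\sigma\bZ/2$ and $G\rtimes_\sigma\bZ$ are not semihyperbolic.
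\end{enumerate}
\end{mythm}

Several weaker failures of invariance are known.
The fundamental group of the unit tangent bundle of a closed hyperbolic surface is quasi-isometric to a CAT(0) group without being CAT(0), but it is semihyperbolic, and it is not virtually CAT(0).
Leary and Minasyan \cite{LM21} showed that biautomaticity is not a quasi-isometry invariant, but their groups are CAT(0).
Groups with pathological centralizers occur among Bridson's combable groups \cite{Bri03}, and among the finite extensions of groups of type F constructed by Leary and Nucinkis \cite{LN03}.
Our example differs from these in having a CAT(0) subgroup of finite index.

\begin{myrmk}
A bounded primitive of an invariant form can be averaged over a finite group, so nothing similar happens for weakly bounded classes.
For CAT(0) structures, the standard substitute for averaging is to embed $G\rtimes_\sigma\bZ/2$ in $G\wr\bZ/2$.
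This gives a proper isometric action on a CAT(0) space, which is not cocompact.
By Theorem \ref{mainthm}, there is in general no way of restoring cocompactness.
\end{myrmk}

\subsection*{Outline of the proof}
Centralizers in a semihyperbolic group are undistorted, so property \ref{it:notsh} follows from property \ref{it:dist}.
The source of the distortion is the von Koch curve.
Although it is not rectifiable, it is the fixed set of a bi-Lipschitz reflection of the plane, as is every quasicircle through infinity by a theorem of Ahlfors \cite{Ahl63}.
We realize a piecewise affine version of this reflection inside the universal cover of a compact locally CAT(0) complex, in two steps.

First, we triangulate the plane by acute triangles, of size comparable to their distance from a polygonal Koch curve, and we identify triangles that look at congruent portions of the curve.
This is in the spirit of the Anderson--Putnam complex of a substitution tiling \cite{AP98}.
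We arrange that the quotient $Z$ branches only along the boundaries of convex polygons, and this makes it locally CAT(0).
It has finitely many triangles at each scale, and it is self-similar at large scales.

Second, we make $Z$ compact.
Once the similarity ratio is an integer, infinitely many rescaled copies of a triangle can be wrapped around a single flat torus.
The union of these tori is a variant of the level sets of Bestvina and Brady \cite{BB97}, in which the height function is multiplied by the similarity ratio along certain loops.
It is locally CAT(0) because the triangles are acute.
Snowflakes made of flat triangles also produce distortion in the groups of Brady and Bridson \cite{BB00}; there the distorted subgroup is cyclic, which cannot happen in a CAT(0) group.

\subsection*{Motivation and applications}

\paragraph{Finite extensions}
The group $G\rtimes_\sigma\bZ$ contains $G\times\bZ$ with index two, and has a finite $3$-dimensional classifying space.
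Hence torsion is not the cause of the phenomenon.

\begin{mycor}\label{cor:finite}
There is a group of type F that is not semihyperbolic, and in particular not CAT(0), but has a CAT(0) subgroup of index two.
\end{mycor}

\paragraph{Quasi-isometrically trivial extensions}
The extension $1\to G\to G\rtimes_\sigma\bZ\to\bZ\to1$ is virtually a direct product, so it is quasi-isometrically trivial.
Its kernel and its quotient are CAT(0).
Thus the theorem of Gersten and Neumann--Reeves on lifting bicombings has no analogue for non-abelian kernels.

\paragraph{Quasi-isometric invariance}
Corollary \ref{cor:finite} already shows that \ref{it:qg} and \ref{it:ft} do not imply semihyperbolicity.
With the help of the simple groups of Burger and Mozes \cite{BM00}, we show that passing to a subgroup of finite index does not repair this.

\begin{mycor}\label{cor:qi}
There are two quasi-isometric groups of type F such that one is CAT(0), while the other has no semihyperbolic subgroup of finite index.
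\end{mycor}

\paragraph{Structure of the paper}
In Section \ref{sec:central} we reduce Theorem \ref{mainthm} to a statement about paths in the fixed set of an involution.
In Section \ref{sec:Z} we construct the self-similar complex $Z$ and show that it is locally CAT(0).
In Section \ref{sec:X} we turn it into a compact complex, and prove Theorem \ref{mainthm} and Corollary \ref{cor:qi}.

\section{Centralizers and fixed sets}\label{sec:central}

We start by recalling the obstruction to semihyperbolicity that we use, see \cite{AB95} or \cite[Chapter III.$\Gamma$.4]{BH99}.

\begin{mylemma}\label{lem:central}
In a semihyperbolic group $\Gamma$, the centralizer $H$ of a finite subset $A$ is finitely generated and undistorted.
\end{mylemma}
\begin{proof}
Let $k\in H$ and $c=c_{1,k}$.
For $a\in A$ we have $a\cdot c=c_{a,ka}$ by \ref{it:eq}.
By \ref{it:ft}, the length of $c(t)^{-1}a\,c(t)$ is therefore bounded independently of $k$ and $t$.
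Two elements that conjugate $A$ in the same way lie in the same right coset of $H$.
So we can write $c(t)=k_tg_t$, where $k_t\in H$ and $g_t$ lies in a fixed finite set, with $g_t=1$ at the two ends of the path.
By \ref{it:qg}, the elements $k_t^{-1}k_{t+1}$ lie in a fixed finite subset of $H$, and $k$ is a product of $O(|k|_\Gamma)$ of them.
\end{proof}

\begin{mylemma}\label{lem:tree}
Let $X$ be a finite connected aspherical complex, and $\sigma$ a simplicial involution whose fixed set $X^\sigma$ has dimension at most one.
Let $x_0\in X^\sigma$, and let $K$ be the subgroup of $G=\pi_1(X,x_0)$ fixed by $\sigma$.
Choose a lift $\ot x_0$ of $x_0$, and let $\cT$ be the component of the preimage of $X^\sigma$ in $\ot X$ that contains it.
Then $\cT$ is a tree, on which $K$ acts freely and cocompactly.
\end{mylemma}
\begin{proof}
Let $\ot\sigma$ be the lift of $\sigma$ fixing $\ot x_0$.
Its fixed set is a union of components of the preimage of $X^\sigma$.
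By Smith's theorem \cite[Section VII.10]{Bro82}, the fixed set of a simplicial involution of a finite-dimensional contractible complex is acyclic modulo $2$.
So it is equal to $\cT$, and it is a tree.
Since $\ot\sigma(g\ot x_0)=\sigma(g)\ot x_0$, we have $g\ot x_0\in\cT$ if and only if $g\in K$.
Thus $K$ is the deck group of the covering of a component of $X^\sigma$ by $\cT$.
\end{proof}

\paragraph{Reformulation of property \ref{it:dist} of Theorem \ref{mainthm}}
In the setting of Lemma \ref{lem:tree}, fix a piecewise Euclidean metric on $X$, not necessarily preserved by $\sigma$.
Suppose that there is $s\in(1,4)$ such that the following holds:
\begin{enumerate}[label=($\ast$)]
\item\label{star} For every $n\ge1$ there is a locally injective path in $X^\sigma$, starting at $x_0$ and of length at least $4^n/2$, which is homotopic in $X$, relative to its endpoints, to a path of length at most $2s^n$.
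\end{enumerate}
These paths lift to geodesics of the tree $\cT$.
Their endpoints are uniformly close to points $k_n\ot x_0$ with $k_n\in K$.
By the \v{S}varc--Milnor lemma, applied to $\cT$ and to $\ot X$, for large $n$ we have $|k_n|_K\ge c\,4^n$ and $|k_n|_G\le Cs^n$.
Hence property \ref{it:dist} holds with $\alpha=\log4/\log s$.

\section{A self-similar complex with a crooked mirror}\label{sec:Z}

We construct $Z$ as a quotient of the plane, with the real axis as a mirror.
Then we change its metric so that the mirror is bent into a Koch curve.

\subsection{Construction of the complex}

Define $\mu:\bZ\to\{1,2,3\}$ by $\mu(0)=1$ and by $\mu(4^km)\equiv m\pmod 4$ whenever $4\nmid m$.
Note that $\mu(4n)=\mu(n)$ for every $n$.
For $p=x+iy\in\bC$ set
\[ r(p)\ =\ \max\{\sqrt3\,|y|,\ 1/4\}. \]
We say that $p$ \textbf{sees} the integer $n$ if $|n-x|<r(p)$.

\begin{mydef}
For $p\in\bC$ and $t\in\bZ$, we write $p\sim p+t$ if $\mu(n+t)=\mu(n)$ for every integer $n$ seen by $p$.
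We set $A_t=\{p\in\bC: p\sim p+t\}$.
\end{mydef}

This is an equivalence relation, invariant under complex conjugation.
For integers $a<b$, let
\[ B[a,b]\ =\ \{p=x+iy\ :\ a+r(p)\le x\le b-r(p)\}. \]
This is a convex hexagon: a rhombus with diagonal $[a,b]$, whose tips at $a$ and $b$ have been cut off.
It has two vertical \textbf{short sides}, and four \textbf{long sides}, which lie on the lines $a+\bR e^{\pm i\pi/6}$ and $b+\bR e^{\pm i\pi/6}$.
We call it a \textbf{box}, or more precisely a $k$-box, if $a,b\in4^k\bZ$ and $b-a\le3\cdot4^k$ for some $k\ge0$.
Every point $p$ lies in a box.
If a $k$-box meets a $k'$-box and $k\le k'$, their intersection is a $k$-box.
So there is a smallest box containing $p$, which we denote by $B(p)$.

\begin{mylemma}\label{lem:boxes}
Let $t=4^km$ with $4\nmid m$.
Then $A_t$ is a disjoint union of $k$-boxes.
In particular, if $p\in A_t$ then $4^k\ge\frac23r(p)$.
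\end{mylemma}
\begin{proof}
Call $n$ a \emph{mismatch} if $\mu(n+t)\ne\mu(n)$.
Every mismatch is a multiple of $4^k$.
Moreover, $4^kn$ is a mismatch whenever neither $n$ nor $n+m$ is divisible by $4$.
So consecutive mismatches $a<b$ satisfy $b-a\le3\cdot4^k$.
The set $A_t$ consists of the points that see no mismatch, so it is the union of the boxes $B[a,b]$ over such pairs.
\end{proof}

We need a triangulation adapted to the boxes.
We obtain it by perturbing the red--green refinement of numerical analysis \cite{BSW83}.

\begin{mylemma}\label{lem:mesh}
There is a triangulation $\cM$ of $\bC$, invariant under complex conjugation, with the following properties:
\begin{enumerate}[label=(\alph*)]
\item\label{m:size} The triangles are acute and fall into finitely many similarity classes. There is $c>0$ such that the sides of any triangle containing $p$ have length between $c\,r(p)$ and $r(p)/100$;
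\item\label{m:dil} Multiplication by $4$ maps the simplices contained in $\{r\ge2\}$ bijectively onto those contained in $\{r\ge8\}$;
\item\label{m:box} Every $k$-box is a subcomplex, and translations by multiples of $4^k$ are simplicial on it.
\end{enumerate}
\end{mylemma}
\begin{proof}
Put $u_\pm=x\pm\sqrt3y$ and $h_j=2^{j-10}$.
The lines on which $u_-$, $u_+$ or $2x$ belongs to $h_j\bZ$ cut the plane into equilateral triangles; call this triangulation $\cL_j$.
For $j\ge1$, let $\Sigma_j$ be the union of the rhombi
\[ \{a\le u_-\le a+2h_j,\ \ b\le u_+\le b+2h_j\},\qquad a,b\text{ odd multiples of }h_j,\quad b-a\ge2^j. \]
It is the region above a zigzag $\partial\Sigma_j$, whose corners have angle $2\pi/3$ and on which $2^j-2h_j\le u_+-u_-\le2^j$.
We have $\Sigma_{j+1}=2\Sigma_j$.
Use $\cL_j$ in the layer between $\partial\Sigma_j$ and $\partial\Sigma_{j+1}$, use the mirror image of this in the lower half-plane, and use $\cL_0$ in the remaining band around the real axis.

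The layers fail to match only at the midpoints of the edges of $\cL_j$ lying on $\partial\Sigma_j$, and at their mirror images.
Such an edge is a side of one triangle of $\cL_j$ in $\Sigma_j$, and no triangle has two sides on the zigzag.
Cut this triangle along the median to that side.
Then push the midpoint away from the opposite vertex by a fixed small multiple of $h_j$.
The two right angles at the midpoint become acute, and all the other angles remain acute.
Do the same in the lower half-plane.

Properties \ref{m:size} and \ref{m:dil} are clear from the construction.
For \ref{m:box}, note that $k$-boxes lie in the band $|u_+-u_-|\le3\cdot4^k$.
For every layer or zigzag meeting this band, $4^k$ is a multiple of $2h_j$.
So they are all invariant under translation by $4^k$.
The long sides of $k$-boxes lie on lines $u_\pm\in4^k\bZ$.
These are lines of each relevant $\cL_j$, and they avoid the midpoints that we moved, because neither coordinate $u_\pm$ of such a midpoint is a multiple of $2h_j$.
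The short sides are unions of edges of $\cL_0$.
\end{proof}

Let $Z=\bC/\!\sim$, and let $q:\bC\to Z$ be the quotient map.
The function $r$ descends to $Z$.

\begin{mylemma}\label{lem:quot}
The triangulation $\cM$ descends to a structure of simplicial complex on $Z$, and $q$ is injective on the closed star of every vertex.
For every $R$, only finitely many vertices of $Z$ have $r\le R$.
\end{mylemma}
\begin{proof}
By Lemmas \ref{lem:boxes} and \ref{lem:mesh}\ref{m:box}, the identifications are simplicial.
Distinct equivalent points $p,p'$ are at distance at least $\frac23r(p)$, so they do not lie in one closed star.

Suppose that the vertices $p_i$ of a simplex are equivalent to the vertices $p_i+t_i$ of another one.
We must show that the two simplices are identified.
Each $t_i$ is a multiple of a power of $4$ which is at least $\frac23r(p_i)$, while $|t_i-t_j|\le r(p_i)/50$.
So all the $t_i$ are equal to the same $t$, and we may assume $t\ne0$.
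The $p_i$ lie in the same box of $A_t$, because a mismatch between their real parts would be seen by them.
By convexity the whole simplex lies in $A_t$.

Finally, the class of $p=x+iy$ is determined by $y$, by $x$ modulo $1$, and by the values of $\mu$ at the integers seen by $p$.
For vertices with $r\le R$ there are finitely many possibilities.
\end{proof}

Complex conjugation induces a simplicial involution $\sigma$ of $Z$.
The Euclidean metric of the plane induces a metric on the simplices of $Z$, which we call the \textbf{straight} metric.

\subsection{Construction of the metric}

Let $\eps>0$ be small, and put
\[ (\theta_1,\theta_2,\theta_3)=(\eps,-2\eps,\eps),\qquad s=2+2\cos\eps<4. \]
Define unit vectors $\omega_n$ and points $z_n$, for $n\in\bZ$, by
\[ \omega_0=1,\quad \omega_n=e^{i\theta_{\mu(n)}}\omega_{n-1},\qquad z_0=0,\quad z_{n+1}=z_n+\omega_n. \]
The vectors $\omega_{4n},\dots,\omega_{4n+3}$ are obtained by multiplying $\omega_{4n}$ by $1,e^{i\eps},e^{-i\eps},1$.
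Together with $\mu(4n)=\mu(n)$, this gives
\begin{equation}\label{eq:koch}
\omega_{4n}=\omega_n,\qquad \omega_{4n-1}=\omega_{n-1},\qquad z_{4n}=s\,z_n.
\end{equation}
So the $z_n$ are the vertices of a polygonal Koch curve with small angles.

Given a box $B=B[a,b]$, let $\phi_B$ be the orientation-preserving similarity that sends $a,b$ to $z_a,z_b$.
To the long sides of $B$ on $a+\bR e^{\pm i\pi/6}$ and $b+\bR e^{\pm i\pi/6}$ we associate, respectively, the \textbf{bent lines}
\[ z_a+\bR\,\omega_ae^{\pm i\pi/6}\qquad\text{and}\qquad z_b+\bR\,\omega_{b-1}e^{\pm i\pi/6}. \]
We define $f:\bC\to\bC$ on a vertex $p$ of $\cM$ according to its position in $B(p)$:
\begin{itemize}
\item If $p$ is on no long side, then $f(p)=\phi_{B(p)}(p)$;
\item If $p$ is on exactly one, then $f(p)$ is the orthogonal projection of $\phi_{B(p)}(p)$ to its bent line;
\item If $p$ is on two of them, then $f(p)$ is the intersection of their bent lines.
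\end{itemize}
We extend $f$ affinely over the triangles.

\begin{mylemma}\label{lem:bend}
For small $\eps$, the map $f$ has the following properties:
\begin{enumerate}[label=(\alph*)]
\item\label{f:angle} It preserves the orientation of every triangle and changes its angles by $O(\eps)$, uniformly over all triangles;
\item\label{f:side} It is an isometry on each box $B[a,a+1]$, and it maps every side of every box into a straight line;
\item\label{f:inv} If $B$ is one of the boxes forming $A_t$, there is an isometry $\iota$ of $\bC$ with $f(p+t)=\iota(f(p))$ for all $p\in B$;
\item\label{f:dil} $f(4p)=s\,f(p)$ for every vertex $p$ with $r(p)\ge2$.
\end{enumerate}
\end{mylemma}
\begin{proof}
\ref{f:angle} The width $b-a$ of $B(p)$ is at least $2r(p)$.
It is at most $16r(p)$, as one sees by considering the least $k\ge0$ with $4^k\ge2r(p)$.
Now let $p_1,p_2,p_3$ span a triangle, and let $k$ be least such that some $B(p_i)$ is a $k$-box.
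Then $4^k$ is comparable to $r(p_1)$, and the endpoints $a,b$ of the three boxes lie among a bounded number of consecutive points of $4^k\bZ$.

By (\ref{eq:koch}), the points $z_{4^kn}$ form a polygon with sides of length $s^k$ and turning angles at most $2\eps$.
The bent lines through them make angles $\pm\pi/6$ with its sides.
Hence, after composing $f$ with a suitable orientation-preserving similarity, we have $|f(p_i)-p_i|=O(\eps4^k)$ for $i=1,2,3$, with a uniform constant.
The claim follows from Lemma \ref{lem:mesh}\ref{m:size}.

\ref{f:side} If $B=B[a,a+1]$, then $B(p)=B$ for all $p\in B$, and $\phi_B$ is an isometry that maps the long sides into their bent lines.
So $f=\phi_B$ on $B$.
Every short side is contained in such a box.
Suppose that a vertex $p$ is on a long side of a box $B[a,b]$, say on a line through $a$.
Then $B(p)$ also has left endpoint $a$, and has a long side on the same line.
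So $f(p)$ is on the corresponding bent line.

\ref{f:inv} Let $B=B[a,b]$ be a $k$-box, so that $4^k$ divides $t$.
For $p\in B$, the box $B(p)$ is a $k'$-box with $k'\le k$, and thus $B(p)+t$ is a box.
By symmetry, $B(p+t)=B(p)+t$.
The polygons $z_a,\dots,z_b$ and $z_{a+t},\dots,z_{b+t}$ have the same turning angles, so they differ by an orientation-preserving isometry $\iota$.
On $B$, the definition of $f$ involves only the first of these polygons, and the claim follows.

\ref{f:dil} The point $4p$ lies in no $0$-box, and it lies in $B[4a,4b]$ if and only if $p$ lies in $B[a,b]$.
So the endpoints of $B(4p)$ are four times those of $B(p)$.
Now apply (\ref{eq:koch}).
\end{proof}

We give each triangle $\Delta$ of $\cM$ the metric of $f(\Delta)$.
By \ref{f:inv} this descends to a piecewise Euclidean metric on $Z$, which we call the \textbf{bent} metric.
The involution $\sigma$ does not preserve it.

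For small $\eps$, all the bent triangles are acute.
The bent angle around a vertex of $\cM$ is a multiple of $2\pi$, and it is close to $2\pi$, so it is equal to $2\pi$.
In the same way, \ref{f:side} implies that at an interior vertex of a side of a box the bent angle is exactly $\pi$ on either side.

\subsection{The complex is locally CAT(0)}

\begin{myprop}\label{prop:Z}
For small $\eps$, every embedded cycle in the link of a vertex of $Z$ has bent length at least $2\pi$.
\end{myprop}
\begin{proof}
Let $p=x+iy$ be a vertex of $\cM$, and put $a=x-r(p)$ and $b=x+r(p)$.
A point close to $p$ sees the integers seen by $p$, and possibly also $a$ or $b$, if these are integers.
The link of $q(p)$ is the union of the circles of directions at the points $p+t\sim p$.
A direction at one of these points is identified with the same direction at another when the additional integers seen in that direction carry the same values of $\mu$.

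We claim that every embedded cycle is of one of the following kinds:
\begin{enumerate}[label=(\Roman*)]
\item\label{c:one} The circle of directions at a point equivalent to $p$;
\item\label{c:two} The union of two half-circles at equivalent points, each cut off by a side of a box that contains the point in its interior;
\item\label{c:three} A cycle of straight length at least $8\pi/3$.
\end{enumerate}
Cycles of the first two kinds have bent length exactly $2\pi$, by the remarks above.
The links have uniformly bounded size, so cycles of the third kind have bent length at least $8\pi/3-O(\eps)$.
Thus the claim implies the proposition.

If neither $a$ nor $b$ is an integer, the link is a circle.

Suppose that exactly one of them is an integer, say $a$.
The directions in which $a$ is not seen form an arc of straight length $\pi$, or $2\pi/3$ if $\sqrt3|y|=1/4$.
The link consists of this arc, together with one copy of the complementary arc for each value of $\mu(a+t)$ that occurs.
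A cycle through the first arc is of kind \ref{c:one}.
Otherwise it consists of two complementary arcs, at points $p'$ and $p'+t$ with different values of $\mu$, and $p'$ is on the boundary of a box of $A_t$.
The cycle is then of kind \ref{c:two} or \ref{c:three}.

Suppose finally that both $a$ and $b$ are integers.
The lines joining $p$ to $a$ and to $b$ cut the circle of directions into four arcs.
In the \emph{inner} arc neither $a$ nor $b$ is seen, in the two \emph{lateral} arcs exactly one is seen, and in the \emph{outer} arc both are.
The lateral arcs have straight length $\pi/3$, and the other two have straight length $2\pi/3$.
So the link is a graph with the following edges:
\begin{itemize}
\item One inner edge, with endpoints $e$ and $e'$;
\item A lateral edge from $e$ to a vertex $l_i$ for each value $i=\mu(a+t)$ that occurs, and a lateral edge from $e'$ to a vertex $m_j$ for each value $j=\mu(b+t)$ that occurs;
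\item An outer edge from $l_i$ to $m_j$ for each pair $(i,j)=(\mu(a+t),\mu(b+t))$ that occurs.
\end{itemize}
This graph is simple and bipartite.
An embedded cycle contains at most four lateral edges, so if it has six or more edges it is of kind \ref{c:three}.
A $4$-cycle of outer edges is of kind \ref{c:three} as well, and a $4$-cycle $e\,l_i\,m_j\,e'$ is of kind \ref{c:one}.

Up to symmetry, the only remaining case is a cycle $e\,l_i\,m_j\,l_{i'}$ with $i\ne i'$.
It comes from two equivalent points $p'$ and $p'+t$, with pairs $(i,j)$ and $(i',j)$.
The box of $A_t$ that contains $p'$ stops at the left integer and continues past the right one.
So $p'$ is in the interior of one of its long sides, and the same holds for $p'+t$ in the translated box.
The paths $e\,l_i\,m_j$ and $e\,l_{i'}\,m_j$ are the half-circles cut off by these sides, and the cycle is of kind \ref{c:two}.
\end{proof}

\subsection{The complex is self-similar}\label{sec:self}

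The results above hold for all $\eps$ in some interval $(0,\eps_0)$.
As $\eps$ varies in it, $s$ takes all values in some interval $(s_0,4)$.
For large $N$, the interval $(s_0^N,4^N)$ contains an integer $S\ge3$.
We fix $\eps$ and $N$ so that
\[ S\ =\ s^N\ \text{ is an integer, and }S\ge3. \]
From now on, $Z$ always carries the bent metric.

If $r(p)\ge2$, then $p\sim p+t$ if and only if $4p\sim4p+4t$.
This is because $\mu(4n)=\mu(n)$, and $\mu$ is $4$-periodic away from the multiples of $4$.
Moreover, by Lemma \ref{lem:boxes}, every point equivalent to $4p$ differs from it by a multiple of $4$.

Say that a vertex of $Z$ has \textbf{generation} $0$ if $r<4$, and generation $g\ge1$ if $4^{1+N(g-1)}\le r<4^{1+Ng}$.
The set $V_g$ of vertices of generation $g$ is finite, and the generations of adjacent vertices differ by at most one.
Let $Z_{\ge g}$ be the subcomplex spanned by the vertices of generation at least $g$.
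By the previous paragraph and Lemmas \ref{lem:mesh}\ref{m:dil} and \ref{lem:bend}\ref{f:dil}, multiplication by $4^N$ induces a simplicial isomorphism
\[ D:Z_{\ge1}\longrightarrow Z_{\ge2}. \]
It maps $V_g$ onto $V_{g+1}$, multiplies all lengths by $S$, and commutes with $\sigma$.

Let $I=V_0\cup V_1$.
The \textbf{type} $\bar v\in I$ of a vertex $v$ is $v$ itself if $v\in I$, and is $D^{1-g}v$ if $v\in V_g$ with $g\ge2$.
At distinct vertices of the same type, the values of $r$ differ by a factor of at least $4$.
Hence the vertices in a closed star have pairwise distinct types.

\section{A compact CAT(0) model}\label{sec:X}

We now wrap $Z$ around finitely many flat tori.
Let $\bT=(\bR/\bZ)^I$, with coordinates $\xi_i$, and let $(e_i)_{i\in I}$ be the standard basis of $\bR^I$.
Put $\rho=1/(S-1)$.
Modulo $1$ we have
\begin{equation}\label{eq:rho}
S\rho\equiv\rho,\qquad \rho\not\equiv0,\qquad \rho/S\not\equiv0,\qquad \rho/S\not\equiv\rho.
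\end{equation}
For a vertex $v$ of generation $g$, set
\[ \lambda_v=\rho/S\quad\text{if }g\le1,\qquad\qquad \lambda_v=\rho S^{g-2}\quad\text{if }g\ge2. \]
Map $Z$ to $\bR^I$, affinely on simplices, by $v\mapsto\lambda_ve_{\bar v}$.
Let $j:Z\to\bT$ be the composition with the projection.

For a triangle $\Delta$ of $Z$, let $T_\Delta\subseteq\bT$ be the projection of the affine plane spanned by the image of $\Delta$ in $\bR^I$.
Call $\Delta$ \textbf{low} if its vertices have generation at most $1$, and \textbf{high} otherwise.
Then $T_\Delta$ is the set of points whose coordinates vanish outside the three types of $\Delta$, and which satisfy, modulo $1$,
\begin{align}
\sum_{v\in\Delta}\xi_{\bar v}\ &\equiv\ \rho/S &&\text{if $\Delta$ is low,}\label{eq:low}\\
\sum_{v\in\Delta\cap V_g}\xi_{\bar v}\ +\ S\sum_{v\in\Delta\cap V_{g-1}}\xi_{\bar v}\ &\equiv\ \rho &&\text{if $\Delta$ is high, with largest generation $g$.}\label{eq:high}
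\end{align}
Here we used $S\rho\equiv\rho$.
Each equation has a coefficient equal to $1$, so it defines a connected embedded $2$-torus.
We give $T_\Delta$ the flat metric for which $j$ is locally isometric on $\Delta$.

If $\Delta$ is high, then $T_{D\Delta}=T_\Delta$ by (\ref{eq:high}).
The two metrics on this torus agree, since $D$ multiplies by $S$ both the lengths and the numbers $\lambda_v$.
Therefore
\[ X\ =\ \bigcup_\Delta T_\Delta \]
is a union of finitely many flat tori.
It is a compact $2$-dimensional polyhedron containing $j(Z)$, and it is connected.

\begin{mylemma}\label{lem:local}
For every $\xi\in X$ there is a vertex $v$ of $Z$ with $\xi_{\bar v}\ne0$ such that each of the tori containing $\xi$ is equal to $T_\Delta$ for some triangle $\Delta\ni v$.
\end{mylemma}
\begin{proof}
By (\ref{eq:rho}) we have $\xi\ne0$.
Choose $i\in I$ with $\xi_i\ne0$.
If $\xi\in T_\Delta$, then $\Delta$ has a vertex of type $i$.
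If $i\in V_0$, there is only one such vertex, and we are done.
Otherwise, let $v_1=i$ and $v_2=Dv_1$.
A low triangle with a vertex of type $i$ contains $v_1$.
A high one can be moved by a power of $D$, without changing its torus, to a high triangle that contains $v_2$.
So if $\xi$ lies in the torus of no low triangle, we can take $v=v_2$.

Suppose that $\xi\in T_\Delta$ with $\Delta$ low.
We show that $v=v_1$ works.
Let $\Delta'\ni v_2$ be a high triangle with $\xi\in T_{\Delta'}$.
Every nonzero coordinate of $\xi$ is indexed by a vertex $w\in\Delta$ whose type also occurs in $\Delta'$.
High triangles have no vertices in $V_0$, so $w\in V_1$.
Since types are distinct in the closed star of $v_2$, the vertex of $\Delta'$ of that type is $Dw\in V_2$.

If the largest generation in $\Delta'$ were $2$, then (\ref{eq:high}) would say that the sum of the coordinates of $\xi$ is $\rho$.
By (\ref{eq:low}) this sum is $\rho/S$, contradicting (\ref{eq:rho}).
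So $\Delta'$ has a vertex of generation $3$.
Hence $D^{-1}\Delta'$ is a high triangle that contains $v_1$ and has the same torus as $\Delta'$.
\end{proof}

\begin{myprop}\label{prop:X}
The metrics of the tori $T_\Delta$ make $X$ a locally CAT(0) piecewise Euclidean complex.
\end{myprop}
\begin{proof}
Let $\xi\in X$, and let $v$ be as in Lemma \ref{lem:local}.
Near $\xi$, the space $X$ is the union of some of the tori $T_\Delta$ with $\Delta\ni v$.
Types are distinct in the closed star of $v$.
So two of these tori meet, near $\xi$, as follows.
If their triangles share an edge $vw$, they meet in the segment through $\xi$ with direction $\lambda_we_{\bar w}-\lambda_ve_{\bar v}$, on which their metrics agree.
Otherwise they meet only at $\xi$.
In particular $X$ is a piecewise Euclidean complex.
By the link condition \cite[Chapter II, Theorems 5.2 and 5.6]{BH99}, it suffices to show that embedded cycles in the link of $\xi$ have length at least $2\pi$.

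If $\xi$ has three nonzero coordinates, it lies in only one torus.
If it has two, then near $\xi$ the space $X$ is a union of planes sharing a line.
In both cases all embedded cycles have length $2\pi$.

Suppose that $\xi_{\bar v}$ is the only nonzero coordinate, and let $L$ be the link of $v$ in $Z$.
Each vertex $w$ of $L$ gives two directions $w^\pm=\pm(\lambda_we_{\bar w}-\lambda_ve_{\bar v})$.
Let $ww'$ be an edge of $L$, of length $\beta$, such that the torus of $vww'$ contains $\xi$.
This torus contributes four edges to the link of $\xi$.
The edges $w^+w'^+$ and $w^-w'^-$ have length $\beta$, and the edges $w^+w'^-$ and $w^-w'^+$ have length $\pi-\beta$.
Since the triangles of $Z$ are acute, $\pi-\beta>\beta$.
So forgetting the signs gives a map from the link of $\xi$ to $L$ that does not increase the lengths of edges.

Let $\gamma$ be an embedded cycle in the link of $\xi$.
Call two consecutive edges of $\gamma$ a \emph{fold} if they have the same image in $L$.
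A fold joins some $w^+$ to $w^-$, and has length exactly $\pi$.
If $\gamma$ has no folds, its image is a closed path without backtracking.
It then contains an embedded cycle of $L$, and has length at least $2\pi$ by Proposition \ref{prop:Z}.
If $\gamma$ has a fold, the rest of $\gamma$ is a path from $w^-$ to $w^+$.
Either this path contains a second fold, or its image contains an embedded cycle of $L$.
In both cases $\gamma$ has length at least $2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $G=\pi_1(X)$.
Property \ref{it:cat} is Proposition \ref{prop:X}.
In particular, $X$ is aspherical.

The involution $\sigma$ of $Z$ preserves generations and commutes with $D$.
So it permutes $I$, and hence the coordinates of $\bT$.
The resulting involution, which we still call $\sigma$, sends $T_\Delta$ to $T_{\sigma\Delta}$ and satisfies $j\sigma=\sigma j$.
It is simplicial for a suitable triangulation of $X$.
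The only types fixed by $\sigma$ are those of the vertices on the real axis, so $\sigma$ does not fix all three types of any triangle.
Thus it fixes no open subset of any $T_\Delta$, and $X^\sigma$ has dimension at most one.

Put $J=j\circ q:\bC\to X$ and $x_0=J(1/4)$.
Then Lemma \ref{lem:tree} applies, and $K$ is a finitely generated free group.
We now verify condition \ref{star}.
For every path $\gamma$ in the plane, $J\gamma$ and $f\gamma$ have the same length.

Let $\gamma_n$ be the real segment $[1/4,\ 4^n-1/4]$.
The path $J\gamma_n$ lies in $X^\sigma$.
It is locally injective, because $q$ is injective on closed stars and $j$ is injective on the subcomplex spanned by $V_0$, as $0<\rho/S<1$.
The segment $\gamma_n$ crosses the $4^n$ boxes $B[a,a+1]$ with $0\le a<4^n$, each along a segment of length $1/2$, and $f$ is an isometry on each of them.
So $J\gamma_n$ has length at least $4^n/2$.

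In the plane, $\gamma_n$ is homotopic to the upper half $\gamma_n'$ of the boundary of the box $B[0,4^n]$.
By (\ref{eq:koch}) we have $z_{4^n}=s^n$ and $\omega_0=\omega_{4^n-1}=1$.
By Lemma \ref{lem:bend}, $f\gamma_n'$ is therefore the upper half of the boundary of the rhombus with diagonal $[0,s^n]$ and sides at angles $\pm\pi/6$, with its tips cut off.
Its length is at most $2s^n/\sqrt3$.
This proves \ref{star}, and hence property \ref{it:dist}.
In particular $K\ne G$, so the automorphism $\sigma$ has order exactly two.

Finally, let $\Gamma=G\rtimes_\sigma\langle t\rangle$, where $t$ has order two or infinite order.
The centralizer of $t$ is $H=K\times\langle t\rangle$, which retracts onto $K$.
If $\Gamma$ were semihyperbolic, Lemma \ref{lem:central} would give, for $k\in K$,
\[ |k|_K\ =\ O(|k|_H)\ =\ O(|k|_\Gamma)\ =\ O(|k|_G). \]
This contradicts property \ref{it:dist}, so property \ref{it:notsh} holds.
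\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qi}]
By \cite{BM00}, there is an infinite simple group $Q$ that acts freely and cocompactly on a product $Y_1\times Y_2$ of regular trees of valence at least three, preserving the factors.
Let $F$ be the stabilizer of a vertex $o\in Y_1$.
It acts freely and cocompactly on $Y_2$, so it is a nontrivial finitely generated free group.
An element of $Q$ commuting with $F$ moves the points of $Y_2$ by a bounded amount, and so acts trivially on $Y_2$.
Since $Q$ is simple, this element is trivial.

Let $W$ be obtained from $Y_1$ by attaching a copy of $X$, along $x_0$, to every vertex of the orbit $Qo$.
It is locally CAT(0).
Let $\psi:F\to\langle\sigma\rangle$ be a homomorphism.
Identifying the union of the copies with $Q\times_FX$, where $F$ acts on $X$ through $\psi$, we get an action of $Q$ on $W$.
Each element maps each copy of $X$ to a copy of $X$ by the identity or by $\sigma$, so the action is uniformly bi-Lipschitz.

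The quotient $(W\times Y_2)/Q$ is a finite aspherical complex.
Its fundamental group $\Lambda_\psi$ is quasi-isometric to the CAT(0) space $\ot W\times Y_2$, which does not depend on $\psi$.
If $\psi$ is trivial, the action is isometric, and $\Lambda_\psi$ is CAT(0).

Now let $\psi$ be surjective.
We have $\Lambda_\psi=P\rtimes Q$, where $P$ is a free product of copies of $G$ indexed by $Q/F$.
The subgroup $F$ acts on the copy $G$ at $o$ through $\psi$, and permutes the other copies.
Let $\Lambda'\le\Lambda_\psi$ have finite index.
It contains $Q$, because $Q$ has no proper subgroups of finite index.
Let $H$ be the centralizer of $F$ in $\Lambda'$.
By the first paragraph, $H\le P$.

The retraction $P\to G$ that kills the other copies commutes with the action of $F$, so it maps $H$ into $K$.
It is the identity on $K\cap\Lambda'$, which is contained in $H$ and has finite index in $K$.
If $\Lambda'$ were semihyperbolic, Lemma \ref{lem:central} would give
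\[ |k|_K\ =\ O(|k|_H)\ =\ O(|k|_{\Lambda'})\ =\ O(|k|_G)\qquad\text{for }k\in K\cap\Lambda'. \]
Then $K$ would be undistorted in $G$, contradicting Theorem \ref{mainthm}.
\end{proof}

\end{document}
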